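# Stochastic Semiflows for Semilinear Evolution Equations and Partial Differential Equations with Non-linear Multiplicative Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth perfect cocycles for semilinear stochastic evolution equations (see's) and stochastic partial differential equations (spde's) in which an infinite-dimensional noise enters non-linearly. In Hilbert space, with linear part $-A$, it is enough that $A$ be positive self-adjoint with $A^{-1}$ of trace class. The diffusion coefficient may be any sufficiently smooth Lipschitz map, and the trace condition cannot be weakened. We also construct compact smooth cocycles for reaction diffusion systems on tori of any dimension, with unbounded diffusion coefficients and spatially rough noise. Space-time white noise in one dimension is included.

*Key words and phrases.* Stochastic semiflow, perfect cocycle, multiplicative noise, generic chaining.

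## 1. Introduction

Lyapunov exponents and invariant manifolds of a stochastic system are defined in terms of a semiflow, that is, a version of the solution which depends regularly on the initial state for each fixed noise path. In finite dimensions, Kolmogorov's continuity theorem supplies such a version ([Ku]). In infinite dimensions that theorem is unavailable, and even a linear equation may have no semiflow ([Sk]).

Mohammed, Zhang and Zhao ([M-Z-Z], Part I, Theorem 2.6) constructed smooth perfect cocycles for the see
$$du=[-Au+F(u)]\,dt+Bu\,dW .$$
Here $A$ has an orthonormal eigenbasis $e_n$ with positive eigenvalues $\mu_n$. The operator $B$ is *linear* and satisfies $\sum_n\mu_n^{-1}\|Be_n\|^2<\infty$, together with a further summability hypothesis, their Condition (B). Their proof rests on a chaos expansion, for which linearity is essential.

The purpose of this article is to remove the linearity. There are two main results.

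* Under the same spectral hypothesis, and without Condition (B), smooth perfect cocycles exist for non-linear diffusion coefficients (Theorem 2.3). In particular, if $A^{-1}$ is of trace class, then $Bu$ may be replaced by any sufficiently smooth Lipschitz function $G(u)$. For a statement of this generality, the spectral hypothesis is also necessary (Theorem 2.4).
* If the coefficients act pointwise, no trace condition is needed. Systems $du=[\Delta u+f(u)]\,dt+\sigma(u)\,dW$ on a torus generate compact smooth cocycles when $f$ has linear growth (Theorem 3.4) or is polynomially dissipative (Theorem 4.1).

For linear noise, see also [F] and [G-P]. Apart from equations which a change of variables turns into random pde's, non-linear noise has been approached through pathwise integration. Rough path theory gives cocycles for bounded smoothing coefficients ([H-N.1]). It also gives cocycles for finite-dimensional noise, provided that $G$ has three bounded derivatives on several spaces of an interpolation scale and that $DG\cdot G$ has a bounded derivative ([H-N.2]). Integrable bounds and invariant manifolds for bounded or linear $G$ are obtained in [G-R].

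For space-time white noise, regularity structures give a local solution map ([H-P]). Esquivel and Weber ([E-W], Corollary 1.3) recently obtained a global flow on $L^\infty$ for the scalar Allen–Cahn equation on the circle with $\sigma\in C_b^5$, and its differentiability for $\sigma\in C_b^6$. Related work on singular equations includes [E-S] and [G]. We work with continuous initial data. Our existence theorems allow systems and unbounded $\sigma$, and ask only that $\sigma$ be Lipschitz with a locally Lipschitz derivative. The pathwise theories also cover non-Brownian noise, which our method does not.

We use Itô integrals only. The central step is a short-time estimate for finitely many solutions, with constants that do not depend on their number. The solutions are approximated by small sets of *adapted processes*, and the equation itself is used to build these sets.

Several ingredients are borrowed. Section 2 uses Talagrand's majorizing measure theorem, and chaining over adapted processes has a precedent in the theory of sequential complexity ([B-D-R]). The covering step in Section 3 adapts the squeezing argument for the dimension of attractors (see [Te]). Difference quotients are treated as additional unknowns, as in [Ku]. Perfection by essential values is a classical device (cf. [A-S]).

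We now fix notation. Let $K$ be a separable Hilbert space with orthonormal basis $(f_k)$. Let $W=\sum_kW^kf_k$ be a two-sided cylindrical Brownian motion on the canonical Wiener space $(\Omega,\mathcal F,P)$. Denote by $(\mathcal F_t)$ the usual augmented filtration of its increments, and by $\theta_t\omega=\omega(t+\cdot)-\omega(t)$ the Wiener shift.

Let $k\ge0$ and $0<\alpha\le1$. A map between Banach spaces is *of class* $C^{k,\alpha}$ if it is $k$ times Fréchet differentiable and its $k$-th derivative is $\alpha$-Hölder continuous on bounded sets. Thus $C^{0,1}$ means Lipschitz on bounded sets.

**Definition 1.1.** A *stochastic $C^{k,\alpha}$ semiflow* on a separable Banach space $X$ is a jointly measurable field $V_{s,t}(x,\omega)\in X$, $-\infty<s\le t<\infty$, such that for every $\omega$:

(i) $(s,t,x)\mapsto V_{s,t}(x,\omega)$ is continuous;

(ii) $V_{s,t}(\cdot,\omega)$ is $C^{k,\alpha}$, with bounds uniform on bounded sets of $(s,t,x)$;

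(iii) $V_{s,s}=\mathrm{id}$, and $V_{s,t}\circ V_{r,s}=V_{r,t}$ for $r\le s\le t$.

**Definition 1.2.** The semiflow *generates a perfect cocycle* if $V_{s+h,t+h}(x,\omega)=V_{s,t}(x,\theta_h\omega)$ for all values of the variables. In that case $U(t,x,\omega):=V_{0,t}(x,\omega)$ satisfies
$$U(t+s,\cdot,\omega)=U(t,\cdot,\theta_s\omega)\circ U(s,\cdot,\omega),\qquad s,t\ge0,\ \omega\in\Omega .$$

## 2. Flows and cocycles of stochastic evolution equations with non-linear noise

Let $-A$ generate a strongly continuous contraction semigroup $T_t$ on a separable real Hilbert space $H$, and let $R\in L(H)$. Consider the see
$$du=[-Au+F(u)]\,dt+G(Ru)\,dW,\quad t>s,\qquad u(s)=x. \tag{2.1}$$
Here $F:H\to H$, and $G$ maps $H$ into the space $L_2(K,H)$ of Hilbert–Schmidt operators. The principal case is $R=I$. Other choices of $R$ allow for noise which depends on the state only through a weaker norm. Solutions are understood in the mild sense.

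Let $\widetilde W$ be an auxiliary cylindrical Brownian motion on $H$.

**Condition (A).** We have $\int_0^1\|RT_t\|_{L_2}^2\,dt<\infty$, and the Gaussian process
$$Y(t)=\int_0^tT_{t-s}^*R^*\,d\widetilde W(s),\qquad 0\le t\le1,$$
has a version with continuous paths in $H$.

Put $\eta(\delta)=E\sup_{t\le\delta}|Y(t)|$. Under Condition (A), Fernique's theorem and dominated convergence give $\eta(\delta)\to0$ as $\delta\to0$. The following criteria are of a familiar kind (cf. [I], [D-Z]).

**Lemma 2.1.** *(i) Condition (A) holds if $A$ is self-adjoint and $R(1+A)^{-1/2}$ is Hilbert–Schmidt.*

*(ii) If $\int_0^1t^{-2\kappa}\|RT_t\|_{L_2}^2dt<\infty$ for some $\kappa\in(0,\frac12)$, then Condition (A) holds and $\eta(\delta)\le C\delta^\kappa$.*

*Proof.* (i) For $i\ge0$, let $\Pi_i$ be the spectral projection of $1+A$ on $[2^i,2^{i+1})$. Put $Y_i=\Pi_iY$ and $b_i=\|R\Pi_i\|_{L_2}$, so that $\sum2^{-i}b_i^2<\infty$. Each $Y_i$ has continuous paths.

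On an interval $J\subset[0,1]$ of length $2^{-i}$, the Itô isometry at the left endpoint and the maximal inequality give $E\sup_J|Y_i|^2\le C2^{-i}b_i^2$. Also $E\langle Y_i(t),x\rangle^2\le C2^{-i}\|R\|^2|x|^2$. Gaussian concentration on each of $2^i$ such intervals yields
$$E\sup_{[0,1]}|Y_i|^2\le C2^{-i}\big(b_i^2+(i+1)\|R\|^2\big).$$
The right side is summable, so the orthogonal series $\sum Y_i$ converges uniformly a.s.

(ii) The factorization formula ([D-Z], Section 5.3) gives
$$Y(t)=c\int_0^t(t-s)^{\kappa-1}T^*_{t-s}Y_\kappa(s)\,ds,$$
where $Y_\kappa$ is Gaussian with bounded second moments. Hence $Y$ is continuous. For $q>1/\kappa$, Hölder's inequality gives $\sup_{t\le\delta}|Y(t)|\le C\delta^{\kappa-1/q}\|Y_\kappa\|_{L^q(0,\delta;H)}$. Now take expectations. ∎

Part (ii) applies when $R=I$, $A$ is positive self-adjoint and $A^{-1+2\kappa}$ is of trace class. It also applies to every contraction semigroup when $R$ is Hilbert–Schmidt.

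### (a) Uniform estimates for families of solutions

Assume Condition (A). The results of this part hold, with the same constants, for any filtration with respect to which $W$ is a Brownian motion. They may therefore be applied after a stopping time, conditionally on the past.

Write $\|\cdot\|_t$ for the norm of $L^2(0,t)$, and put $(T\diamond g)(t)=\int_0^tT_{t-s}g(s)\,dW(s)$. We use three known results.

* **Exponential maximal inequality** ([H-S]). The process $T\diamond g$ has continuous paths. There is an absolute constant $c_0\in(0,1]$ such that, if $g$ is progressive and $\|g\|_\delta^2\le v$ a.s. for a constant $v$, then
$$E\exp\Big(\frac{c_0}{v}\sup_{t\le\delta}|T\diamond g(t)|^2\Big)\le2. \tag{2.2}$$
* **Majorizing measure theorem** ([Ta], Theorem 2.4.1). For $\mathcal S\subset L^2(0,\delta;H)$, let $\Gamma(\mathcal S)$ be the supremum of $E\max_{z\in\mathcal S_0}\int_0^\delta\langle z,d\widetilde W\rangle$ over finite $\mathcal S_0\subset\mathcal S$. There are sets $\mathcal N_j\subset\mathcal S$ with $\#\mathcal N_j\le2^{2^j}$ such that, with an absolute constant $C$,
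$$\sup_{z\in\mathcal S}\sum_{j\ge0}2^{j/2}\operatorname{dist}(z,\mathcal N_j)\le C\,\Gamma(\mathcal S). \tag{2.3}$$
* **Kirszbraun's theorem.** A Lipschitz map from a subset of one Hilbert space into another extends to the whole space with the same Lipschitz constant.

For $0<\delta\le1$, let $\mathcal K=\mathcal K_\delta$ be the convex set of paths
$$\psi(t)=\sum_i1_{\{t\ge t_i\}}T_{t-t_i}x_i+\int_0^tT_{t-s}\phi(s)\,ds,\qquad0\le t\le\delta,$$
where the sum is finite, $t_i\ge0$, and $\sum_i|x_i|+\int_0^\delta|\phi|\,ds\le1$.

The set $R\mathcal K$ lies in the closed convex hull of the paths $1_{\{t\ge s\}}RT_{t-s}x$, $|x|\le1$. The Wiener integral of such a path is $\langle x,\int_s^\delta T^*_{t-s}R^*d\widetilde W(t)\rangle$. Reversing time, we obtain
$$\Gamma(R\mathcal K)\le\eta(\delta). \tag{2.4}$$

The next lemma splits a stochastic convolution into a multiple of a path in $\mathcal K$ and an adapted remainder. The bound on the remainder does not grow as the exceptional probability decreases.

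**Lemma 2.2.** *Put $C_0=(5/c_0)^{1/2}$. Let $g$ be progressive with $\|g\|_\delta<\infty$ a.s., let $\sigma>0$, and let $n\ge1$ be an integer. There is a progressive process $r=r[g,\sigma,n]$ such that, outside an event of probability at most $(2e^{-5})^n$:*

*(i) $\sup_{t\le\delta}|r(t)|\le C_0\sigma$;*

*(ii) for every $t\le\delta$ with $\|g\|_t<\sigma$, the path $T\diamond g-r$ agrees on $[0,t]$ with an element of $C_0\sqrt n\,\sigma\mathcal K$.*

*Proof.* For $0\le k\le n$, let $\tau_k=\delta\wedge\inf\{t:\|g\|_t^2\ge k\sigma^2/n\}$. Put
$$Z_k=T\diamond(g1_{(\tau_{k-1},\tau_k]}),\qquad o_k=\sup_t|Z_k(t)|.$$
For $t\ge\tau_k$ we have $Z_k(t)=T_{t-\tau_k}Z_k(\tau_k)$, so $o_k$ is $\mathcal F_{\tau_k}$-measurable. Applying (2.2) conditionally on each $\mathcal F_{\tau_{k-1}}$ gives
$$E\exp\Big(c_0n\sigma^{-2}\sum_ko_k^2\Big)\le2^n .$$
Thus $\sum o_k^2\le C_0^2\sigma^2$ outside an event of the stated probability.

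Define $r=\sum_kZ_k1_{[\tau_{k-1},\tau_k)}$. Then (i) holds. On $[0,\tau_n]$,
$$T\diamond g(t)-r(t)=\sum_k1_{\{t\ge\tau_k\}}T_{t-\tau_k}Z_k(\tau_k),\qquad\sum_k|Z_k(\tau_k)|\le C_0\sqrt n\,\sigma .$$
This proves (ii). ∎

**Definition 2.1.** Let $\Phi:H\to L_2(K,H)$ be continuous. A *$\Phi$-family* is a finite collection of adapted processes $y_a$, $a\in\mathcal I$, with stopping times $s_a\ge0$, called *birth times*, and progressive drifts $\phi_a$. We require that $y_a(t)=0$ for $t<s_a$, and that for $t\ge s_a$
$$y_a(t)=T_{t-s_a}y_a(s_a)+\int_{s_a}^tT_{t-s}\phi_a(s)\,ds+\int_{s_a}^tT_{t-s}\Phi(Ry_a(s))\,dW(s).$$
Let $M\ge1$. The family is *$M$-regular up to* a stopping time $\tau$ if there is a non-random set $\mathcal O$, on which $\Phi$ is bounded by $M$ and $M$-Lipschitz, such that
$$|y_a(t)|\le M,\qquad|\phi_a(t)|\le M,\qquad Ry_a(t)\in\mathcal O\qquad(s_a\le t<\tau).$$

No relation between the drifts of different members is assumed.

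**Theorem 2.1.** *There is $c>0$, depending only on $\|R\|$, with the following property. If $0<\varepsilon,\delta\le1$ and $\eta(\delta)+\delta^{1/4}\le c\varepsilon M^{-2}$, then every family which is $M$-regular up to $\tau$ satisfies*
$$P\Big\{\max_a\sup_{s_a\le t\le\delta\wedge\tau}|y_a(t)-T_{t-s_a}y_a(s_a)|>\varepsilon\Big\}\le\delta^2. \tag{2.5}$$

*Proof. Step 1: normalization.* Adjoin to $y_a$ the real coordinate $1_{\{t\ge s_a\}}$, on which $T_t$ and $R$ act as the identity. This increases $\eta(\delta)$ by at most $2\sqrt\delta$. The map given by $(0,0)\mapsto0$ and $(z,1)\mapsto(\Phi(z),0)$, $z\in\mathcal O$, is $M$-Lipschitz. Extend it by Kirszbraun's theorem.

Suppress all drift, noise and births from time $\tau$ on, and divide the processes by $3M$. Keeping the same letters, we now have on $[0,\delta]$
$$y_a=\psi_a+T\diamond g_a,\qquad g_a=1_{[0,\tau)}\Phi(Ry_a),\qquad\psi_a\in\mathcal K,\qquad|y_a|\le1, \tag{2.6}$$
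where $\Phi$ is globally $M$-Lipschitz and $\Phi(0)=0$. The original drift contributes at most $M\delta\le\varepsilon/2$ to (2.5). It is therefore enough to show that, with probability at least $1-\delta^2$,
$$\max_a\sup_{t\le\delta}|T\diamond g_a(t)|\le16C_0\sigma_*,\qquad\sigma_*:=\frac{\varepsilon}{96C_0M}. \tag{2.7}$$

*Step 2: adapted nets.* Let $\mathcal N_j$ satisfy (2.3) for $\mathcal S=2R\mathcal K$. Choose $j_0\ge0$ with $\delta^{-1/2}\le2^{j_0}<2\delta^{-1/2}$, and $J\ge j_0+3$ with $2^{2^J}\ge\#\mathcal I$.

We define finite sets of progressive processes. Put $\mathcal A_j=\{0\}$ for $j_0\le j\le j_0+2$, and $\mathcal A_J=\{g_a:a\in\mathcal I\}$. For $j_0<i\le J$ and $j_0\le j<J-3$, put recursively
$$\mathcal R_i=\{r[m-m',2^{-l}\sigma_*,2^i]:\ m\in\mathcal A_i,\ m'\in\mathcal A_{i-1},\ l=0,\dots,i\},$$
$$\mathcal A_{j+3}=\Big\{1_{[0,\tau)}\Phi\Big(z+R\sum_{j_0<i\le j}r_i\Big):\ z\in\mathcal N_j,\ r_i\in\mathcal R_i\Big\}.$$
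By induction, $\#\mathcal A_j\le2^{2^j}$. Indeed, $\mathcal R_i$ involves at most $(i+1)2^{2^i+2^{i-1}}\le2^{2^{i+1}}$ triples $(m,m',l)$, and so $\#\mathcal A_{j+3}\le2^{2^j+2^{j+2}}$.

Let $\Omega'$ be the event that the conclusions of Lemma 2.2 hold for all these triples. Then
$$1-P(\Omega')\le\sum_{i>j_0}(8e^{-5})^{2^i}\le2e^{-4\delta^{-1/2}}\le\delta^2.$$
After discarding a null set, we may also assume that $T\diamond(m-m')=T\diamond m-T\diamond m'$ for the finitely many pairs involved. The rest of the proof is pathwise.

*Step 3: a continuity argument.* Fix $\omega\in\Omega'$ and define
$$d_{a,j}(t)=\min_{m\in\mathcal A_j}\|g_a-m\|_t,\qquad S(t)=\max_a\sum_{j=j_0}^{J-1}2^{j/2}d_{a,j}(t).$$
The function $S$ is continuous, and $S(0)=0$. We claim that $S(t)<\sigma_*$ implies $S(t)\le\sigma_*/2$.

Suppose that $S(t)<\sigma_*$, and fix $a$. Choose minimizers $m_j\in\mathcal A_j$, with $m_{j_0}=0$ and $m_J=g_a$. Then
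$$\|m_i-m_{i-1}\|_t\le d_{a,i}(t)+d_{a,i-1}(t)<\sigma_* .$$
Let $\sigma_i$ be the smallest of the numbers $2^{-l}\sigma_*$, $0\le l\le i$, which exceeds $\|m_i-m_{i-1}\|_t$. Then $\sigma_i\le2\|m_i-m_{i-1}\|_t+2^{-i}\sigma_*$. Hence
$$\sum_{i=j_0+1}^J2^{i/2}\sigma_i\le2(1+\sqrt2)S(t)+(1+\sqrt2)\sigma_*\le8\sigma_*. \tag{2.8}$$
Put $r_i=r[m_i-m_{i-1},\sigma_i,2^i]\in\mathcal R_i$. Summing the decompositions of Lemma 2.2 gives, on $[0,t]$,
$$T\diamond g_a=\zeta+\sum_{i=j_0+1}^Jr_i,\qquad\zeta\in8C_0\sigma_*\mathcal K\subset\mathcal K,\qquad\sup|r_i|\le C_0\sigma_i. \tag{2.9}$$
Thus $Ry_a=z+R\sum_ir_i$ on $[0,t]$, where $z=R(\psi_a+\zeta)\in2R\mathcal K$. By the definition of $\mathcal A_{j+3}$,
$$d_{a,j+3}(t)\le M\operatorname{dist}(z,\mathcal N_j)+C_0M\|R\|\sqrt\delta\sum_{i>j}\sigma_i,\qquad j_0\le j<J-3 .$$
For $j\le j_0+2$ we have $d_{a,j}(t)\le M\|R\|\sqrt\delta$ and $2^{j/2}\le C\delta^{-1/4}$. Summing these bounds with the help of (2.3), (2.4) and (2.8), we get
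$$S(t)\le CM\big(\eta(\delta)+\delta^{1/4}\big),$$
where $C$ depends only on $\|R\|$. If $c$ is small, the right side is at most $\sigma_*/2$. This proves the claim.

By continuity, $S(\delta)<\sigma_*$. Now (2.8) and (2.9), with $t=\delta$, give (2.7). ∎

Fix $\delta_0(\varepsilon,M)\in(0,\frac12]$ such that (2.5) holds for all $\delta\le\delta_0(\varepsilon,M)$. If $\eta(\delta)\le C\delta^\kappa$, we may take $\delta_0=c(\varepsilon/M)^b$ for some $b,c>0$.

Condition (A) passes to finite products of copies of $H$ and $\mathbf R$, with $T_t$ and $R$ acting componentwise. Write a point of such a product as $(p,w)$, where $w=(w^1,\dots,w^m)\in H^m$ and $p$ collects the remaining coordinates, if any. Given integers $d_i\ge1$, called degrees, put
$$[w]=\max_i|w^i|^{1/d_i},\qquad S_\lambda(p,w)=(p,\lambda^{-d_1}w^1,\dots,\lambda^{-d_m}w^m).$$
The map $S_\lambda$ turns a $\Phi$-family into an $S_\lambda\Phi S_\lambda^{-1}$-family.

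**Theorem 2.2.** *Let $y_a=(p_a,w_a)$ be a $\Phi$-family with $[w_a(s_a)]\le\rho$, and let $\tau$ be a stopping time. Put $\tau(\lambda)=\inf\{t:\max_a[w_a(t)]\ge\lambda\}$. Suppose that, for every $\lambda\ge\rho$, the family $S_\lambda y_a$ is $M$-regular up to $\tau\wedge\tau(\lambda)$. Then for $\ell>0$, integers $n\ge1$ and $\delta\le\delta_0(\frac14,M)$,*
$$P\Big\{\max_a\sup_{t<\tau\wedge\ell}[w_a(t)]>2^n\rho\Big\}\le\delta^{\,n-2\ell/\delta}. \tag{2.10}$$

*Proof.* Let $\tau_0=0$ and $\tau_n=\tau(2^n\rho)$ for $n\ge1$. On $\{\tau_n<\tau\}$, restart the family $S_\lambda y_a$ at time $\tau_n$, with $\lambda=2^{n+1}\rho$. Every rescaled component of $w_a$ has norm at most $\frac12$ at the new birth time $s_a\vee\tau_n$. If $\tau_{n+1}<\tau$, one of these components has norm $1$ at time $\tau_{n+1}$. Since $T_t$ is a contraction, (2.5) gives
$$P\{\tau_{n+1}<\tau,\ \tau_{n+1}-\tau_n\le\delta\mid\mathcal F_{\tau_n}\}\le\delta^2.$$
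Define $\nu$ by $e^{-\nu\delta}=\delta^2$. By induction, $E[e^{-\nu\tau_n};\tau_n<\tau]\le(2\delta^2)^n\le\delta^n$. Therefore $P\{\tau_n<\tau\wedge\ell\}\le e^{\nu\ell}\delta^n$, which gives (2.10). ∎

The bounds (2.5) and (2.10) do not involve $\#\mathcal I$. By monotone convergence, they hold for countable families as well.

### (b) Construction of the cocycle

**Theorem 2.3.** *Assume Condition (A). Let $F$ be of class $C^{0,1}$ with $|F(x)|\le C(1+|x|)$. Let $G$ be globally Lipschitz and of class $C^{1,1}$. Then there is a stochastic $C^{0,1}$ semiflow $V$ on $H$ with the following properties.*

*(i) For every $(s,x)$, the process $V_{s,\cdot}(x)$ is the mild solution of (2.1), and $V$ generates a perfect cocycle.*

*(ii) For all $\ell>0$ and $q,\rho\ge1$,*
$$E\sup_{0\le s\le t\le\ell,\ |x|\le\rho}|V_{s,t}(x)|^q\le C_{q,\ell}\,\rho^q.$$

*(iii) If $T_t$ is compact for $t>0$, then for all $s<t$ and all $\omega$ the map $V_{s,t}(\cdot,\omega)$ takes bounded sets into relatively compact sets.*

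*Suppose in addition that $F\in C^{k,\alpha}$ and $G\in C^{k+1,1}$, where $k\ge1$. Then:*

*(iv) $V$ is a $C^{k,\alpha}$ semiflow, and its derivatives are strongly measurable. Under the hypothesis of (iii), $DV_{s,t}(x,\omega)$ is compact for $s<t$.*

*(v) Assume that $\eta(\delta)\le C\delta^\kappa$ for some $\kappa>0$, and that $D^jF$ ($j\le k$) and $D^jG$ ($j\le k+1$) grow at most polynomially. Then for all $\ell,\rho,q$,*
$$E\Big(\log^+\sup_{0\le s\le t\le\ell,\ |x|\le\rho,\ 1\le j\le k}\|D^jV_{s,t}(x)\|\Big)^q<\infty.$$
*The same holds with no rate for $\eta$ if $G$ is affine and $DF,\dots,D^kF$ are bounded.*

*Proof.* Denote the mild solution by $u(s,t,x)$. By the standard theory ([D-Z], Chapter 7, with localization), solutions with $\mathcal F_s$-measurable initial values are global and unique, and depend continuously in probability on those values.

Let $\mathcal D$ be a countable dense $\mathbf Q$-linear subspace of $H$, and put $\mathcal D_\rho=\{x\in\mathcal D:|x|\le\rho\}$. All families below are indexed by rational birth times and by points of $\mathcal D$. By stationarity, it suffices to prove estimates for times in $[0,\ell]$. All degrees equal $1$ until Step 5.

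*Step 1: boundedness.* Put
$$N_{\rho,\ell}=\sup\{|u(s,t,x)|:\ s\in\mathbf Q,\ 0\le s\le t\le\ell,\ x\in\mathcal D_\rho\}.$$
Apply Theorem 2.2 with $w=u$. For $\lambda\ge1$, the rescaled coefficient $\lambda^{-1}G(\lambda\,\cdot)$ is Lipschitz and bounded on bounded sets, uniformly in $\lambda$. Also $\lambda^{-1}|F(u)|\le2C$ while $|u|\le\lambda$. Thus $M$ depends on neither $\lambda$ nor $\rho\ge1$. Since $\delta$ in (2.10) may be taken arbitrarily small,
$$EN_{\rho,\ell}^q\le C_{q,\ell}\,\rho^q. \tag{2.11}$$

Let $\tau^N$ be the infimum of the times $t$ at which some $|u(s,t,x)|$, with rational $s\ge0$ and $x\in\mathcal D_\rho$, exceeds $N$. This is a stopping time, and $\tau^N\to\infty$ a.s.

In Steps 2–4 we use only global solvability, the a.s. finiteness of every $N_{\rho,\ell}$, and the regularity of $F$ and $G$ on bounded sets.

*Step 2: Lipschitz dependence.* For $x\ne x'$ in $\mathcal D_\rho$, write $u=u(s,\cdot,x)$, $u'=u(s,\cdot,x')$ and $z=(u'-u)/|x'-x|$. The noise coefficient of $z$ is $G_1(Ru,Ru')Rz$, where
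$$G_1(y,y')=\int_0^1DG(y+\mu(y'-y))\,d\mu .$$
It is linear in $Rz$, and is Lipschitz on bounded sets as a function of $(Ru,Ru',Rz)$. Before $\tau^N$, the drift of $z$ is bounded by $C_N|z|$.

Theorem 2.2 therefore applies with $p=(u,u')$, $w=z$ and $\tau=\tau^N$. Letting $N\to\infty$, we find that a.s.
$$|u(s,t,x')-u(s,t,x)|\le C_{\rho,\ell}(\omega)|x'-x| \tag{2.12}$$
for all rational $s$, all $0\le s\le t\le\ell$ and all $x,x'\in\mathcal D_\rho$.

For rational $s$, let $V_{s,t}$ be the continuous extension of $u(s,t,\cdot)$ from $\mathcal D$ to $H$. If $\chi$ is $\mathcal F_s$-measurable, approximation by $\mathcal D$-valued variables shows that $V_{s,\cdot}(\chi)$ is the solution starting from $\chi$. By uniqueness and continuity, a.s. $V_{s,t}=V_{s',t}\circ V_{s,s'}$ for all rational $s\le s'$ and all $t\ge s'$.

*Step 3: arbitrary initial times and compactness.* Put
$$m_\rho(h)=\sup\{|V_{s,t}(x)-T_{t-s}x|:\ s\in\mathbf Q\cap[0,\ell],\ s\le t\le s+h,\ |x|\le\rho\}.$$
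Apply Theorem 2.1 on each interval $[ih,(i+2)h]$ to the solutions born in $[ih,(i+1)h]$. For fixed $\varepsilon$ and $N$, and all small $h$,
$$P\{m_\rho(h)>\varepsilon,\ \tau^N\ge\ell+1\}\le(1+\ell/h)(2h)^2.$$
Since $m_\rho$ is monotone, $m_\rho(h)\to0$ a.s. as $h\to0$, for all $\rho$ and $\ell$.

Set $V_{s,t}(x)=x$ for $t<s$. For rational $0\le s\le s'\le\ell$ and $|x|\le\rho$, the flow property and (2.12) on a larger ball give
$$\sup_{t\le\ell}|V_{s,t}(x)-V_{s',t}(x)|\le C(\omega)\Big(m_\rho(s'-s)+\sup_{r\le s'-s}|T_rx-x|\Big).$$
Hence $V$ extends continuously to all real $s$. The Lipschitz bounds, the bound by $m_\rho$ and the flow property persist.

For real $s$, take rationals $s_n\downarrow s$ in the identity $u(s,t,x)=V_{s_n,t}(u(s,s_n,x))$. This shows that $V_{s,\cdot}(x)$ is the solution. Assertion (ii) now follows from (2.11).

For $0\le s<t\le\ell$ and $|x|\le\rho$, the points $V_{s,t-h}(x)$, $0<h\le t-s$, lie in a ball of some radius $\rho'(\omega)$. Therefore $V_{s,t}(x)$ is within distance $m_{\rho'}(h)$ of the image of that ball under $T_h$. Letting $h\to0$ proves (iii) for a.a. $\omega$.

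*Step 4: smoothness.* We use induction on $k$, for all equations having the three properties listed at the end of Step 1. For the moment, $s$ is rational.

Let $k=1$. For $x,e\in\mathcal D$, let $v$ solve the linear equation
$$dv=[-Av+DF(u)v]\,dt+DG(Ru)Rv\,dW,\qquad v(s)=e. \tag{2.13}$$
Its coefficients are pathwise locally bounded, so $v$ is global. Theorem 2.2, with $p=u$ and $w=v/|e|$, gives $|v(t)|\le C_{\rho,\ell}(\omega)|e|$. As $v$ is a.s. $\mathbf Q$-linear in $e$, we have $v(t)=L_{s,t}(x)e$ for a bounded operator $L_{s,t}(x)$.

Use the notation of Step 2, and put $e=x'-x$ and $w=(u'-u-v)/|e|^{1+\alpha}$. By Taylor's formula, the noise coefficient of $w$ is
$$DG(Ru)Rw+|e|^{1-\alpha}G_2(Ru,Ru')(Rz,Rz),$$
where
$$G_2(y,y')=\int_0^1(1-\mu)D^2G(y+\mu(y'-y))\,d\mu$$
is Lipschitz on bounded sets. Before $\tau^N$, the drift of $w$ is at most $C_N(|w|+|z|^{1+\alpha})$.

Take $p=(u,u',z,|e|^{1-\alpha})$, and stop as soon as some $|u|$ or $|z|$ exceeds $N$. For $\lambda\ge1$, the rescaling $S_\lambda$ merely multiplies the inhomogeneous terms in the equation for $w$ by $\lambda^{-1}$. So Theorem 2.2 applies. It shows that
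$$\mathcal E(x,x'):=V_{s,t}(x')-V_{s,t}(x)-L_{s,t}(x)(x'-x)$$
satisfies $|\mathcal E(x,x')|\le C_{\rho,\ell}(\omega)|x'-x|^{1+\alpha}$ on $\mathcal D_\rho$.

For any $e\in\mathcal D$,
$$(L_{s,t}(x)-L_{s,t}(x'))e=\mathcal E(x',x'+e)-\mathcal E(x,x'+e)+\mathcal E(x,x').$$
Taking the supremum over $|e|\le|x'-x|$ shows that $L_{s,t}$ is $\alpha$-Hölder on bounded subsets of $\mathcal D$. Both estimates extend to $H$. Thus $V_{s,t}\in C^{1,\alpha}$ and $DV_{s,t}=L_{s,t}$, with uniform bounds.

Now let $k\ge2$. Equations (2.1) and (2.13) together form an equation of type (2.1) on $H^2$, with drift in $C^{k-1,\alpha}$ and noise coefficient in $C^{k,1}$. By the bound on $v$, it has the three required properties. Its semiflow is $(x,e)\mapsto(V_{s,t}(x),DV_{s,t}(x)e)$, which is $C^{k-1,\alpha}$ by induction. The bounds, and hence the Taylor remainders, are uniform over $|e|\le1$. Therefore $DV_{s,t}:H\to L(H)$ is $C^{k-1,\alpha}$.

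A pointwise limit of maps which are bounded in $C^{k,\alpha}$ on each ball is again $C^{k,\alpha}$, with the same bounds. Indeed, the derivatives are uniformly approximated by finite differences, and so converge strongly. This covers irrational $s$.

The derivatives are strongly measurable, being limits of difference quotients. Finally, the Fréchet derivative of a compact map is compact.

*Step 5: integrability.* Let $e_1,\dots,e_k\in\mathcal D_1$. For non-empty $I\subset\{1,\dots,k\}$, put $v_I=D^{\#I}V_{s,t}(x)(e_i)_{i\in I}$. By repeated use of Step 4, the drift and the noise coefficient of $v_I$ are
$$\sum_\pi D^{\#\pi}F(u)(v_J)_{J\in\pi}\qquad\text{and}\qquad\sum_\pi D^{\#\pi}G(Ru)(Rv_J)_{J\in\pi},$$
where $\pi$ runs over the partitions of $I$.

Take $p=u$ and $w=(v_I)$, and give $v_I$ the degree $\#I$. These equations are invariant under $S_\lambda$. Hence Theorem 2.2 applies up to $\tau^N$, with $M$ polynomial in $N$. We may take $\delta=cN^{-b}$ for some $b,c>0$, and then
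$$P\Big\{\sup_a\sup_{t<\ell}[w_a(t)]>2^n\Big\}\le P\{N_{\rho,\ell}>N\}+\delta^{\,n-2\ell/\delta}.$$
Choose $N=c'n^{1/b}$, with $c'$ so small that $2\ell/\delta\le n/2$. By (2.11), the right side decays faster than any power of $n$.

If $G$ is affine and the derivatives of $F$ are bounded, omit $p$ and take $\tau=\infty$. Then $M$ is constant and (2.10) applies directly. This proves (v).

*Step 6: perfection.* Off a Borel set of full measure, redefine $V_{s,t}=T_{t-s}$. All the pathwise properties above then hold for every $\omega$.

For $r\in\mathbf R$, put $V^r_{s,t}(x,\omega)=V_{s-r,t-r}(x,\theta_r\omega)$. By uniqueness and continuity, $V^r=V$ a.s. for each $r$. Let $\Omega^*$ be the set of $\omega$ such that $V^r(\omega)=V^{r'}(\omega)$ for Lebesgue-a.e. $(r,r')$. Equality can be tested at countably many points $(s,t,x)$. Hence $\Omega^*$ is measurable, and $P(\Omega^*)=1$ by Fubini's theorem. The identity
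$$V^r_{s,t}(x,\theta_h\omega)=V^{r+h}_{s+h,t+h}(x,\omega) \tag{2.14}$$
shows that $\Omega^*$ is invariant under every $\theta_h$.

On $\Omega^*$, replace $V$ by the essential value of $r\mapsto V^r$. This value equals $\int_0^1V^r\,dr$, and so is measurable. Off $\Omega^*$, use $T_{t-s}$. The new semiflow equals $V$ a.s. and has the same pathwise properties. By (2.14), it generates a perfect cocycle. ∎

For the operators considered in [M-Z-Z], the hypothesis on $A$ is the best possible.

**Theorem 2.4.** *Suppose that $\dim K=\infty$, and that $H$ has an orthonormal basis $(e_n)$ with $Ae_n=\mu_ne_n$, $\mu_n>0$. The following are equivalent.*

*(a) $\sum_n(1+\mu_n)^{-1}|Re_n|^2<\infty$.*

*(b) Equation (2.1) generates a $C^{0,1}$ perfect cocycle for all $F$ and $G$ as in the first part of Theorem 2.3.*

*(c) For $F=0$ and every bounded linear $G$, the field $x\mapsto u(0,1,x)$ has a continuous version.*

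*When $R=I$, condition (a) says that $A^{-1}$ is of trace class.*

*Proof.* Lemma 2.1 and Theorem 2.3 show that (a) implies (b). Clearly (b) implies (c).

Assume (c), and identify $H$ with a closed subspace of $K$. Let $\Pi$ be the orthogonal projection onto $(Re_1)^\perp$, and put $G(z)f=\langle\Pi z,f\rangle e_1$. Since $\Pi Re_1=0$,
$$u(0,1,x)=T_1x+X(x)e_1,\qquad X(x)=\int_0^1e^{-\mu_1(1-s)}\langle\Pi RT_sx,dW(s)\rangle .$$
A continuous version of $X$ is a.s. $\mathbf Q$-linear on $\mathcal D$. It therefore equals $\langle\cdot,\chi\rangle$ for a Gaussian vector $\chi$ in $H$. Thus
$$c\sum_n(1+\mu_n)^{-1}|\Pi Re_n|^2\le\sum_nEX(e_n)^2=E|\chi|^2<\infty.$$
The operator $(I-\Pi)R$ has rank at most one, so (a) follows. ∎

**Remark.** Let $B$ be linear with $\sum\mu_n^{-1}\|Be_n\|^2<\infty$, which is the weakest of the three alternative hypotheses in [M-Z-Z]. Write $B=GR$ in polar form, with $R=(B^*B)^{1/2}$. Then (a) holds, so Theorem 2.3 gives their $C^{k,\alpha}$ cocycle without Condition (B). In this case, Theorem 2.2 applied to $w=u/(1+|x|)$ also gives all moments of $\sup|V_{s,t}(x)|/(1+|x|)$, the supremum being over $x\in H$ and $0\le s\le t\le\ell$. The Hilbert–Schmidt property of the derivatives, stated in [M-Z-Z] for linear noise, is not addressed here.

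## 3. Semilinear stochastic partial differential equations: drift of linear growth

Let $X=C(\mathbf T^d,\mathbf R^n)$, with the supremum norm, and let $T_t$ be the heat semigroup. Consider the Itô system
$$du=[\Delta u+f(u)]\,dt+\sigma(u)\,dW,\qquad u(s)=x\in X, \tag{3.1}$$
where $f:\mathbf R^n\to\mathbf R^n$ and $\sigma:\mathbf R^n\to\mathbf R^{n\times n'}$ act pointwise.

**Condition (W).** The space $K$ is continuously embedded in $L^r(\mathbf T^d,\mathbf R^{n'})$ for some $r\in(d,\infty)$.

This covers space-time white noise when $d=1$. It covers every noise $\sum_i\sigma_i(\xi)W^i$ with $\sup_\xi\sum_i|\sigma_i(\xi)|^2<\infty$. For $d\ge2$ it also covers $K=H^s(\mathbf T^d)$ for all $s>d/2-1$, which is the whole range in which the additive equation has function-valued solutions.

Put $\beta=(1-d/r)/16$. Until Theorem 3.4, constants depend only on $d,r,n,n'$ and the embedding.

Condition (A) fails for the Laplacian with $R=I$ when $d\ge2$. We use locality in its place. For $\xi\in\mathbf T^d$ and $0<h\le1$, define
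$$\pi(\zeta)=e^{-|\zeta-\xi|/\sqrt h},\qquad\|v\|_{\xi,h}=\|\pi v\|_\infty ,$$
where $|\zeta-\xi|$ is the distance on the torus. The Gaussian form of the heat kernel and Hölder's inequality give
$$\|\nabla^jT_tv\|_{\xi,h}\le C_{j,q}\,t^{-j/2-d/(2q)}\|\pi v\|_{L^q},\qquad0<t\le h,\quad1\le q\le\infty. \tag{3.2}$$

**Lemma 3.1.** *If $g$ is progressive and $\|g(t)\|_{\xi,h}\le1$ for all $t$, then*
$$P\Big\{\sup_{t\le h}\|T\diamond g(t)\|_{\xi,h}>\lambda h^{4\beta}\Big\}\le Ce^{-c\lambda^2},\qquad\lambda>0.$$

*Proof.* Put $\kappa=4\beta$ and $Y(t)=\int_0^t(t-s)^{-\kappa}T_{t-s}g(s)\,dW(s)$. By (3.2) with $q=r$,
$$\pi(\zeta)^2\sum_k|T_t(gf_k)(\zeta)|^2\le n\sup_{|\varphi|_K\le1}\|T_t(g\varphi)\|_{\xi,h}^2\le Ct^{-d/r}.$$
Since $1-2\kappa-d/r=2\kappa$, the Burkholder inequality gives $\|\pi(\zeta)Y(t,\zeta)\|_{L^p(\Omega)}\le C\sqrt p\,h^\kappa$ for $t\le h$ and $p\ge2$.

Fix $q>(1+d/2)/\kappa$. The factorization formula and (3.2) give
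$$\|T\diamond g(t)\|_{\xi,h}\le C\int_0^t(t-s)^{\kappa-1-d/(2q)}\|\pi Y(s)\|_{L^q}\,ds\le C\|\pi Y\|_{L^q([0,h]\times\mathbf T^d)}.$$
For $p\ge q$, the last expression has $L^p(\Omega)$-norm at most $C\sqrt p\,h^\kappa$. The tail bound follows. ∎

Without the weight, the same calculation shows that $T\diamond g$ is continuous in $X$ and that
$$E\sup_{t\le\ell}\|T\diamond g(t)\|_\infty^p\le C_{p,\ell}\,E\int_0^\ell\|g\|_\infty^p\,dt$$
for large $p$. Thus the usual existence, uniqueness and stability theory for individual solutions holds in $X$.

Consider now a finite family in $X$ as in Definition 2.1, with $R=I$, in the normalized form
$$y_a(t)=T_{t-s_a}y_a(s_a)+\int_{s_a}^tT_{t-s}\phi_a\,ds+Z_a(t),\qquad Z_a=T\diamond\big(1_{[0,\tau)}\Phi(y_a)\big). \tag{3.3}$$
Here $\Phi$ acts pointwise, and for some $L,\Lambda\ge1$,
$$\Phi(0)=0,\qquad\operatorname{Lip}\Phi\le L,\qquad\|y_a(t)\|_\infty\le1,\qquad\|\phi_a(t)\|_\infty\le\Lambda .$$
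Write
$$Z_a^s(t)=Z_a(t)-T_{t-s}Z_a(s),\qquad y_{ab}=y_a-y_b,\qquad Z^s_{ab}=Z^s_a-Z^s_b.$$
If $a$ and $b$ are born by time $s$, then
$$\|y_{ab}(t)-T_{t-s}y_{ab}(s)-Z^s_{ab}(t)\|_\infty\le2\Lambda(t-s). \tag{3.4}$$

**Lemma 3.2.** *Fix $s$, $\xi$ and $h\le L^{-4/\beta}$. On the event that $a$ and $b$ are born by time $s$, the inequality*
$$\sup_{s\le t\le s+h}\|Z^s_{ab}(t)\|_{\xi,h}\le h^{3\beta}\big(\|y_{ab}(s)\|_{\xi,h}+\Lambda h\big) \tag{3.5}$$
*fails with conditional probability at most $C\exp(-ch^{-3\beta/2})$, given $\mathcal F_s$.*

*Proof.* Let $Q=\|y_{ab}(s)\|_{\xi,h}+\Lambda h$. Stop the integrand of $Z^s_{ab}$ when $\|y_{ab}\|_{\xi,h}$ reaches $C_1Q$. The stopped integrand has norm at most $C_1LQ$.

Apply Lemma 3.1 with $\lambda=h^{-\beta}/(C_1L)\ge h^{-3\beta/4}/C_1$. Outside an event of the stated probability, the stopped convolution is bounded by $h^{3\beta}Q$. If $C_1$ is large, (3.2) and (3.4) then show that the stopping does not occur by time $s+h$. ∎

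**Proposition 3.3.** *There is $\delta_1>0$ with the following property. If $\delta\le\min(\delta_1,L^{-4/\beta})$, then with probability at least $1-\exp(-\delta^{-\beta/2})$,*
$$\|Z^s_a(t)\|_\infty\le\delta^\beta(1+\Lambda\delta)\qquad\text{for all }a\text{ and all }s_a\le s\le t\le\delta .$$

*Proof.* Add to the family the zero process, born at time $0$. Put
$$h_0=\delta,\qquad m_\nu=\lceil h_\nu^{-\beta/(2d)}\rceil,\qquad h_{\nu+1}=h_\nu/m_\nu .$$
Divide $[0,\delta]$ into intervals of length $h_\nu$, which form *generation* $\nu$. Each of them has $m_\nu$ children in the next generation.

Call such an interval $I=[s,s+h]$ *good* if, for all $a,b$ born by time $s$ and all $\xi$,
$$\sup_{t\in I}|Z^s_{ab}(t,\xi)|\le h^{2\beta}\|y_{ab}(s)\|_{\xi,h}+\Lambda h^{1+\beta}. \tag{3.6}$$
Moving $\xi$ by at most $\sqrt h$ changes $\|\cdot\|_{\xi,h}$ by a factor of at most $e$. So for small $h$, the interval is good provided that
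$$\sup_{t\in I}\|Z^s_{ab}(t)\|_{\xi,h}\le o(1)\big(h^{2\beta}\|y_{ab}(s)\|_{\xi,h}+\Lambda h^{1+\beta}\big) \tag{3.7}$$
for all such $a,b$ and all $\xi$ in a $\sqrt h$-net of $Ch^{-d/2}$ points. Here and below, $o(1)$ tends to $0$ with $h$, uniformly in the family and in $\Lambda$.

Our main claim is that, for small $h$,
$$P\{I\text{ is not good, but all its children are good}\}\le\exp(-h^{-\beta}). \tag{3.8}$$
Fix $\xi$ in the net, and write $\|\cdot\|=\|\cdot\|_{\xi,h}$. Let $m$ be the number of children, and put $h'=h/m$ and $t_i=s+ih'$. In Steps 1–3 we consider only indices born by time $s$. In Steps 1 and 2 we assume that all the children are good.

*Step 1: a crude bound.* We have $\pi(\zeta)\|v\|_{\zeta,h'}\le\|v\|$ for every $\zeta$. Hence (3.6) for a child implies
$$\sup_{t_i\le t\le t_{i+1}}\|Z^{t_i}_{ab}(t)\|\le h'^{\,2\beta}\|y_{ab}(t_i)\|+\Lambda h'^{\,1+\beta}. \tag{3.9}$$
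Sum over consecutive children, using (3.2). Note that
$$mh'^{\,2\beta}\le2h^{3\beta/2},\qquad mh'^{\,1+\beta}=m^{-\beta}h^{1+\beta}.$$
Inserting the sum into (3.4) and absorbing the small multiple of $\sup\|y_{ab}\|$, we obtain
$$\sup_{t_i\le t\le s+h}\|y_{ab}(t)\|\le C\big(\|y_{ab}(t_i)\|+\Lambda h\big). \tag{3.10}$$
Consequently, for $i<j\le m$,
$$\sup_{t_i\le t\le t_j}\|Z^{t_i}_{ab}(t)\|\le C(j-i)h'^{\,2\beta}\|y_{ab}(t_i)\|+o(1)\Lambda h^{1+\beta}. \tag{3.11}$$

*Step 2: a small net.* Let $i_0=\lceil1/\beta\rceil$, which is less than $m$ for small $h$, and put $t^*=t_{i_0}$. We show that there is a set $\mathcal C$ of at most $\exp(h^{-\beta})$ indices such that
$$\min_{a'\in\mathcal C}\|y_{aa'}(t^*)\|\le C_2\Lambda h\qquad\text{for every }a. \tag{3.12}$$

Start at time $t_0$ with one class, of diameter at most $\rho_0=2$. Suppose that a class has diameter at most $\rho_i$ at time $t_i$, and fix a member $b$. By (3.4) and (3.9), every member $a$ satisfies
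$$\|y_{ab}(t_{i+1})-T_{h'}y_{ab}(t_i)\|\le h^{2\beta}\rho_i+3\Lambda h .$$
Outside the ball $\{|\zeta-\xi|\le\sqrt h\log(1/h)\}$ we have $\pi\le h$. There, any two members differ by at most $2h$ in the weighted norm.

Cover the ball by $C(\sqrt m\log(1/h))^d$ cubes of side $\sqrt{h'}$. On a cube with centre $\zeta$, consider the functions $\rho_i^{-1}\pi(\zeta)T_{h'}y_{ab}(t_i)$, rescaled to the unit cube. By (3.2), they lie in a fixed ball of $C^{8d}$.

By the theorem of Kolmogorov and Tikhomirov ([K-T]), a ball of $C^j([0,1]^d)$ can be covered by $\exp(C\varepsilon^{-d/j})$ sets of diameter $\varepsilon$ in the supremum norm. Take $j=8d$ and $\varepsilon=h^{2\beta}$ on every cube. Since $m^{d/2}\le Ch^{-\beta/4}$, the class splits into at most
$$\exp\big(Ch^{-\beta/2}\log^d(1/h)\big)$$
classes. At time $t_{i+1}$, each has diameter at most $\rho_{i+1}=C(h^{2\beta}\rho_i+\Lambda h)$.

After $i_0$ steps, $\rho_{i_0}\le C_2\Lambda h$, and for small $h$ there are at most $\exp(h^{-\beta})$ classes. Choosing one index from each class gives (3.12).

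*Step 3: proof of (3.8).* For every $\omega$, let $\mathcal C$ be the first set, in a fixed enumeration, which consists of at most $\exp(h^{-\beta})$ indices born by time $s$ and satisfies (3.12). Let $\mathcal C$ be empty if there is no such set. Then $\mathcal C$ is $\mathcal F_{t^*}$-measurable.

Apply Lemma 3.2 at time $t^*$ to all pairs in $\mathcal C$, for each $\xi$ in the net. The total probability of failure is at most
$$Ch^{-d/2}\exp\big(2h^{-\beta}-ch^{-3\beta/2}\big)\le\exp(-h^{-\beta}).$$

Suppose that there is no failure and that all the children are good. On $[s,t^*]$, inequality (3.7) follows from (3.11), because $i_0$ is fixed and $h'/h\to0$. For $t\ge t^*$, choose $a',b'\in\mathcal C$ close to $a,b$ as in (3.12), and write
$$Z^s_{ab}(t)=T_{t-t^*}Z^s_{ab}(t^*)+Z^{t^*}_{aa'}(t)+Z^{t^*}_{a'b'}(t)+Z^{t^*}_{b'b}(t).$$
The first term is controlled by the bound just proved. By (3.11), the second and fourth terms are at most
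$$Ch^{3\beta/2}\Lambda h+o(1)\Lambda h^{1+\beta}=o(1)\Lambda h^{1+\beta}.$$
By (3.5), (3.10) and (3.12), the third term is at most $Ch^{3\beta}(\|y_{ab}(s)\|+\Lambda h)$. This proves (3.7), and hence (3.8).

*Step 4: conclusion.* Apply Lemma 3.2 to all pairs of the finite family. It shows that generation $\nu$ contains an interval which is not good with probability at most
$$C(\#\mathcal I)^2h_\nu^{-1-d/2}\exp(-ch_\nu^{-3\beta/2}).$$
This tends to $0$ as $\nu\to\infty$. Working backwards from such a generation by (3.8), we get
$$P\{\text{some interval is not good}\}\le\sum_\nu h_\nu^{-1}\exp(-h_\nu^{-\beta})\le\exp(-\delta^{-\beta/2}).$$

Suppose that all intervals are good, and let $s\ge s_a$. Up to its left endpoint, $[s,\delta]$ is a union of non-overlapping intervals, at most $m_\nu$ of which belong to generation $\nu+1$, for each $\nu\ge0$. Apply (3.6) to these intervals, with $b$ the zero process. By the continuity of $Z_a$,
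$$\|Z^s_a(t)\|_\infty\le\sum_\nu\big(2h_\nu^{3\beta/2}+\Lambda m_\nu^{-\beta}h_\nu^{1+\beta}\big)\le\delta^\beta(1+\Lambda\delta),$$
provided that $\delta_1$ is small. ∎

**Theorem 3.4.** *Assume Condition (W). Let $f$ be locally Lipschitz and of linear growth. Let $\sigma$ be globally Lipschitz and of class $C^{1,1}$. Then (3.1) has a stochastic $C^{0,1}$ semiflow on $X$ satisfying assertions (i)–(iii) of Theorem 2.3. In particular, it generates a compact perfect cocycle.*

*If $f\in C^{k,\alpha}$ and $\sigma\in C^{k+1,1}$, where $k\ge1$, then assertion (iv) holds. If moreover $D^jf$ ($j\le k$) and $D^j\sigma$ ($j\le k+1$) grow at most polynomially, then the estimate in (v) holds.*

*Proof.* In Definition 2.1, take $R=I$, let $\Phi$ act pointwise, and let $\mathcal O$ be a subset of Euclidean space containing the values $y_a(t,\xi)$. Regard real coordinates as constant functions, which $T_t$ preserves.

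Step 1 of the proof of Theorem 2.1 brings an $M$-regular family to the form (3.3), with $L=M$ and $\Lambda=1$. Kirszbraun's theorem is now applied in Euclidean space. Proposition 3.3 then gives (2.5), for any fixed number of components, with
$$\delta_0(\varepsilon,M)=c(\varepsilon/M)^{4/\beta}.$$

The proofs of Theorems 2.2 and 2.3 use only (2.5), separability, the strong continuity and contractivity of $T_t$, and the solution theory for individual initial values. In the present setting, every auxiliary noise coefficient in those proofs acts pointwise. They therefore apply with $X$ in place of $H$. Finally, $T_t$ is compact on $X$ for $t>0$. ∎

## 4. Semilinear stochastic partial differential equations: dissipative drift

We now replace linear growth of $f$ by the following hypothesis.

**Condition (D).** The function $f$ is locally Lipschitz, and there are $q>1$ and $c_1,c_2>0$ such that
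$$|f(z)|\le c_2(1+|z|^q),\qquad f(z)\cdot z\le c_2-c_1|z|^{q+1},\qquad z\in\mathbf R^n.$$

The Allen–Cahn drift $f(z)=z-|z|^2z$ is an example. We combine Proposition 3.3 with the customary device of subtracting the stochastic convolution and using the maximum principle (cf. [C]).

**Theorem 4.1.** *Theorem 3.4 remains true when linear growth of $f$ is replaced by Condition (D). Moreover, there are $c,C,\lambda_0>0$ such that, for $\lambda\ge\max(2\rho,\lambda_0)$,*
$$P\Big\{\sup_{0\le s\le t\le\ell,\ \|x\|_\infty\le\rho}\|V_{s,t}(x)\|_\infty>\lambda\Big\}\le C(1+\ell)e^{-\lambda^c}. \tag{4.1}$$

*Proof.* Take finitely many local solutions $u_a$, born at times $s_a\ge0$, with possibly random initial values of norm at most $\rho$. Let $\tau$ be the first time at which $\max_a\|u_a\|_\infty=\lambda$.

It suffices to bound $P\{\tau\le\ell\}$ by the right side of (4.1). Indeed, this gives global solvability and (2.11), and linear growth of the drift was used for nothing else.

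Stop the drift, noise and births at $\tau$. Then the processes $\frac12(u_a/\lambda,1_{\{t\ge s_a\}})$ form a family (3.3), with $L$ independent of $\lambda\ge1$ and $\Lambda=C\lambda^{q-1}$. Put
$$c_3=4^{-q-2}c_1,\qquad h=c_3^{-1}\lambda^{1-q}.$$
Apply Proposition 3.3, with $\delta=2h$, on each interval $[ih,(i+2)h]$ with $0\le ih\le\ell$. Let $\mathcal Z_a^s$ be the stochastic convolution of $\sigma(u_a)$ started at time $s$. Since $\Lambda h$ is constant, we obtain
$$\|\mathcal Z^s_a(t)\|_\infty\le Ch^\beta\lambda=o(\lambda),\qquad s_a\le s\le t\le\min(s+h,\tau,\ell), \tag{4.2}$$
for all $a$, outside an event of probability at most $(1+\ell/h)\exp(-(2h)^{-\beta/2})$. This probability has the required form. It remains to show that (4.2) excludes $\tau\le\ell$ when $\lambda$ is large.

Suppose that $\tau\le\ell$ and $\|u_a(\tau)\|_\infty=\lambda$. Put $s=\max(s_a,\tau-h)$ and $v=u_a-\mathcal Z_a^s$. On $[s,\tau]$, the function $v$ is a mild solution of $\partial_tv=\Delta v+f(u_a)$.

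Wherever $|v|\ge\lambda/2$, we have $\lambda/4\le|u_a|\le\lambda$ and $|v|\le2\lambda$. At such points, for large $\lambda$,
$$f(u_a)\cdot v\le c_2-c_1(\lambda/4)^{q+1}+o(\lambda^{q+1})\le-c_3\lambda^q|v| .$$
Also $v(t+t')=T_{t'}\big(v(t)+t'f(u_a(t))\big)+o(t')$ in $X$ as $t'\downarrow0$, and $T_{t'}$ is a contraction. Hence the upper right derivative of $\|v\|_\infty$ is at most $-c_3\lambda^q$ whenever $\|v\|_\infty\ge\lambda/2$. Thus
$$\|v(\tau)\|_\infty\le\max\big\{\lambda/2,\ \|v(s)\|_\infty-c_3\lambda^q(\tau-s)\big\}.$$
If $s=s_a$, then $\|v(s)\|_\infty\le\lambda/2$. If $s=\tau-h$, then $\|v(s)\|_\infty\le\lambda=c_3\lambda^qh$. In both cases $\|v(\tau)\|_\infty\le\lambda/2$. By (4.2), $\|u_a(\tau)\|_\infty<\lambda$, which is a contradiction. ∎
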